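\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsfonts, latexsym}
\usepackage[margin=3cm]{geometry}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}\ }

\newtheorem{definition}{\bf Definition}[section]
\newtheorem{theorem}[definition]{\bf Theorem}
\newtheorem{lemma}[definition]{\bf Lemma}
\newtheorem{proposition}[definition]{\bf Proposition}
\newtheorem{corollary}[definition]{\bf Corollary}

\begin{document}

\title{\sc The marked length spectrum determines the volume in pinched negative curvature}
\author{Claude}
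\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
\smallskip
\noindent We show that two complete manifolds of finite volume and pinched negative curvature with the same marked length spectrum have the same volume and the same volume entropy. In fact their geodesic flows are conjugate by a homeomorphism which preserves the Liouville measure. The dimension, the pinching and the cusps are arbitrary, neither manifold is assumed locally symmetric, and no bound on the derivatives of the curvature is needed. This answers questions of Peign\'e and Sambusetti. The proof recovers the Liouville current from the cross-ratio by counting the singular values of an oscillatory kernel.

\section{Introduction}

Let $\bar X_1=\Gamma\backslash X_1$ and $\bar X_2=\Gamma\backslash X_2$ be negatively curved manifolds whose fundamental groups are identified with one group $\Gamma$. They have the same {\em marked length spectrum} if every $\gamma\in\Gamma$ has the same translation length $\ell(\gamma)=\inf_x d(x,\gamma x)$ in $X_1$ and in $X_2$. Burns and Katok \cite{BK} asked whether this forces closed manifolds to be isometric. The answer is yes for surfaces \cite{Ot1,Cr} and for nearby metrics \cite{GL}. It is also yes when one metric is locally symmetric, by the minimal entropy theorem \cite{BCG}, once one knows that the two manifolds have the same entropy and the same volume.

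Of these two equalities, that of the volumes is the delicate one. The length spectrum provides a conjugacy of the geodesic flows which is a priori only continuous, whereas the volume is the integral of a differential form. For closed manifolds, Stokes' formula settles the case of a $C^1$ conjugacy \cite{CK}, and Hamenst\"adt \cite{Ha} treated the case where one of the flows has a $C^1$ Anosov splitting. See \cite{Bu} for a quantitative version, and \cite{GRH1,GRH2} for results on the regularity of conjugacies.

For manifolds with cusps, rigidity is known for surfaces \cite{Cao}, and there are local results for metrics whose ends are exactly hyperbolic \cite{GBL}. Peign\'e and Sambusetti \cite{PS} proved rigidity when $\bar X_2$ is locally symmetric and $\bar X_1$ is pinched and satisfies the same upper curvature bound as $\bar X_2$. They also isolated two obstacles to using the finite volume version \cite{St} of the minimal entropy theorem. First, it was not known whether the volume is preserved by a conjugacy, even of class $C^1$. Second, the length spectrum visibly determines the critical exponent of $\Gamma$, but the {\em volume entropy}
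$$Ent(\bar X)=\limsup_{R\to\infty}\frac1R\log\vol B(o,R)$$
can be strictly larger than this exponent \cite{DPPS}. We remove both obstacles, for arbitrary pairs of metrics. All metrics are smooth, and {\em pinched} means that the sectional curvature lies between two negative constants.

\begin{theorem}\label{teor1}
Let $\bar X_1$ and $\bar X_2$ be complete manifolds of finite volume and pinched negative curvature with the same marked length spectrum. There is a homeomorphism $S\bar X_1\to S\bar X_2$ of the unit tangent bundles which conjugates the geodesic flows and maps the (unnormalized) Liouville measure of $\bar X_1$ to that of $\bar X_2$. In particular
$$\vol(\bar X_1)=\vol(\bar X_2).$$
Moreover, given $o_i\in X_i$, there is a constant $C$ such that, for all $R>C$,
$$\vol B(o_1,R-C)\le \vol B(o_2,R)\le\vol B(o_1,R+C).$$
Hence $Ent(\bar X_1)=Ent(\bar X_2)$.
\end{theorem}

\begin{corollary}\label{cor}
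Let $\bar X_1$, $\bar X_2$ be complete manifolds of dimension at least $3$, of finite volume and pinched negative curvature. If their geodesic flows are conjugate by a time-preserving homeomorphism, then they have the same volume and the same volume entropy.
\end{corollary}

Theorem \ref{teor1} comes from a statement about ideal boundaries, in which no equivariance is required. Recall that the {\em Liouville current} of $X$ is the measure $\Lambda$ on the space of oriented geodesics such that $\Lambda\otimes dt$ is the Liouville measure of $SX$.

\begin{theorem}\label{teor2}
Let $X_1$ and $X_2$ be the universal coverings of two complete manifolds of finite volume and pinched negative curvature. Every homeomorphism $X_1(\infty)\to X_2(\infty)$ which preserves the cross-ratio maps the Liouville current of $X_1$ to that of $X_2$.
\end{theorem}

Under these hypotheses the usual tools of smooth hyperbolic dynamics are not available. The derivatives of the curvature may grow arbitrarily fast in the cusps, and the horospherical distributions need not be H\"older continuous, even when the curvature is close to $-1$ \cite{BBB}. We therefore do not try to differentiate the conjugacy.

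Instead we consider, for a large parameter $\lambda$, the kernel $e^{-2i\lambda(\xi|\eta)}$ built from the Gromov product. Up to multiplying its rows and columns by numbers of modulus one, it depends only on the cross-ratio. We localize it, with suitable weights, to a small set $O$ of geodesics. Using the geometry of $X_2$, we approximate it by a kernel of rank at most $(\lambda/2\pi)^{n-1}\Lambda_2(O)$. Using the geometry of $X_1$, we show that it has about $(\lambda/2\pi)^{n-1}\Lambda_1(O)$ significant singular values. This second step compares the kernel with the Schr\"odinger group of $X_1$ at a time of order $\log\lambda$. It is possible because the mean curvature of horospheres is H\"older continuous {\em in the mean} as soon as the curvature is pinched (Proposition \ref{propmean}).

Several ingredients are borrowed from analysis. Comparing two densities by counting eigenvalues is Landau's method \cite{La}; for smooth contact Anosov flows on closed manifolds, the volume also appears in a Weyl law in \cite{FT}. Smoothing a phase at the scale $\lambda^{-1/2}$ comes from Smith's parametrix \cite{Sm}. The propagation of Lagrangian states for logarithmic times is studied, for smooth flows, in \cite{Sch}, and our commutator estimate is of Friedrichs type, as in \cite{DL}. Proposition \ref{propmean} rests on a form of velocity averaging \cite{GLPS}.

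We do not prove that $\bar X_1$ and $\bar X_2$ are isometric, and our method does not work without the lower bound on the curvature.

\medskip
{\small\noindent {\sc Notations.} The letters $C$, $c$ stand for positive constants which may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. The symbols $o(1)$ and $O(\lambda^{-\infty})$ refer to $\lambda\to\infty$; the latter means $O(\lambda^{-N})$ for every $N$. An integral operator is identified with its kernel. We write $V^t$ for its transpose and $\|V\|_{\HS}$ for its Hilbert--Schmidt norm, which is the $L^2$ norm of the kernel.\par}

\section{Geometry at infinity in pinched curvature}

In this section $X$ is complete and simply connected, of dimension $n=m+1\ge2$, with $-b^2\le K_X\le-1$. In the theorems above, both metrics can be brought to this form by a common rescaling. We fix an origin $o\in X$ and give $SX$ the Sasaki metric. The geodesic flow is $\phi_t$, the footpoint of $v\in SX$ is $\pi v$, and the endpoints of its geodesic are $v^\pm\in X(\infty)$.

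For $y\in X$ put $\beta_y(x)=d(x,y)-d(o,y)$. Letting $y\to\xi\in X(\infty)$ gives the Busemann function $\beta_\xi$. The Gromov product of two distinct points of $X\cup X(\infty)$ is
$$(y|y')=-\tfrac12\min_X\,(\beta_y+\beta_{y'}),$$
and the minimum is attained exactly on the geodesic joining them. The function $d_\infty(\xi,\eta)=e^{-(\xi|\eta)}$ is a distance on $X(\infty)$ \cite{Bo}. The {\em cross-ratio} of four distinct boundary points is
$$\frac{d_\infty(\xi_1,\xi_3)\,d_\infty(\xi_2,\xi_4)}{d_\infty(\xi_1,\xi_4)\,d_\infty(\xi_2,\xi_3)}.$$

Let $y_\infty$ be the endpoint of the ray from $o$ through $y$. Comparison of angles with $\mathbb H^2$ bounds the differences of the gradients of the functions $\beta$. Since these functions vanish at $o$, on any bounded subset of $X$ we get
\begin{equation}\label{eqbeta}
|\beta_\xi-\beta_\eta|\le C\,d_\infty(\xi,\eta),\qquad |\beta_y-\beta_{y_\infty}|\le Ce^{-d(o,y)}.
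\end{equation}
Jacobi fields grow at most like $e^{b|t|}$, so on any bounded subset of $SX$
\begin{equation}\label{eqholder}
d_\infty(v^\pm,w^\pm)\le C\,d(v,w)^{1/b}.
\end{equation}

\subsection{Spheres and horospheres}

Along a geodesic $\gamma$, the shape operators of spheres and horospheres solve the Riccati equation
$$U'+U^2+\cR=0,\qquad \cR=R(\cdot,\dot\gamma)\dot\gamma;$$
see \cite{HIH}. For horospheres one has $1\le U\le b$, and for spheres of radius at least $1$ one has $1\le U\le C$. The difference $Z$ of two solutions $U,\tilde U\ge1$ satisfies $Z'=-UZ-Z\tilde U$, so it decays like $e^{-2t}$. It follows that $\beta_y$ depends continuously on $y\in X\cup X(\infty)$ in the $C^2$ topology, on compact sets not containing $y$.

Let $H(v)\in[m,mb]$ be the trace of the shape operator, at $\pi v$, of the horosphere centered at $v^-$. It is a continuous function on $SX$. In polar coordinates $y=\pi\phi_rv$ about a point, write the volume element as $dy=J(r,v)\,dr\,dv$. Then $\partial_r\log J=\Delta r$, and for $r\ge1$
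\begin{equation}\label{eqJ}
|\Delta r-H(\phi_rv)|\le Ce^{-2r},\qquad J(r,v)\asymp\exp\int_0^rH(\phi_sv)\,ds .
\end{equation}

\subsection{The Liouville current}

Let $\G$ be the space of oriented geodesics, that is, of pairs $(\xi^-,\xi^+)$ of distinct boundary points. Consider a hypersurface with coordinates $z\in\R^m$. A geodesic which crosses it transversally at $z$ with velocity $v$ has coordinates $(z,p)$, where $p_j=\langle v,\partial_{z_j}\rangle$. In these coordinates $\Lambda=dz\,dp$.

Suppose that $y^+=\pi\phi_rv$ and $y^-=\pi\phi_{-r'}v$, with $r,r'\ge1$. Polar coordinates about $y^-$ give $dy^+dy^-=J(r+r',\phi_{-r'}v)\,d\Lambda\,dr\,dr'$. By (\ref{eqJ}) and the symmetry $J(r',\phi_{-r'}v)=J(r',-v)$, we obtain
\begin{equation}\label{eqtwopoints}
dy^+dy^-\asymp J(r,v)\,J(r',-v)\,d\Lambda\,dr\,dr'.
\end{equation}

Now fix a geodesic $(\xi_0^-,\xi_0^+)$ and a point $x_0$ on it. We use the hypersurface obtained by exponentiating the hyperplane $\R^m\subset T_{x_0}X$ normal to the geodesic, and we regard the $\beta_y$ as functions of $z\in\R^m$.

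\begin{definition}\label{defbox}
A {\em box} around $(\xi_0^-,\xi_0^+)$ consists of a closed ball $\Sigma\subset\R^m$ centered at $0$ and of disjoint compact neighbourhoods $\Omega^\pm$ of $\xi_0^\pm$ in $X\cup X(\infty)$ such that:

\noindent (a) the functions $\beta_y$, $y\in\Omega^-\cup\Omega^+$, form a compact subset of $C^2(2\Sigma)$, and their Hessians are at least $\frac12$;

\noindent (b) for $y^\pm\in\Omega^\pm$, the geodesic from $y^-$ to $y^+$ crosses $\frac12\Sigma$, at an angle at least $\pi/4$.
\end{definition}

Boxes exist, because the Hessians of $\beta_{\xi_0^\pm}$ at $z=0$ are at least $1$. The crossing point in (b) is the unique minimum point of the strictly convex function $\beta_{y^-}+\beta_{y^+}$ on $2\Sigma$; in particular the geodesic meets $2\Sigma$ only once. We call this point $z(y^-,y^+)$, and we let $\cD(y^-,y^+)$ be the determinant of the Hessian of $\beta_{y^-}+\beta_{y^+}$ there. The function $\cD$ is continuous and positive. A geodesic $(\xi^-,\xi^+)$ {\em belongs to the box} if $\xi^\pm\in\Omega^\pm$.

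\section{Length spectrum and volume}

Here we deduce Theorem \ref{teor1} and its corollary from Theorem \ref{teor2}. Indices $1$ and $2$ refer to the two metrics.

We begin with a remark. Suppose that $X_1(\infty)$ and $X_2(\infty)$ are identified by a homeomorphism preserving the cross-ratio; in particular the dimensions agree. Put $\delta(\xi,\eta)=(\xi|\eta)_2-(\xi|\eta)_1$. The number $\varphi(\xi)=\frac12\big(\delta(\xi,\eta)+\delta(\xi,\zeta)-\delta(\eta,\zeta)\big)$ does not depend on $\eta$ and $\zeta$. So $\varphi$ is a continuous function, and
\begin{equation}\label{eqphi}
(\xi|\eta)_2=(\xi|\eta)_1+\varphi(\xi)+\varphi(\eta).
\end{equation}
In particular the two distances $d_\infty$ are bi-Lipschitz equivalent.

\pf{Theorem \ref{teor1}}
The construction of the conjugacy is known, and we recall it. Both actions of $\Gamma$ are geometrically finite \cite{Bow}. They have the same maximal parabolic subgroups, since the parabolic elements are the nontrivial elements of length zero. Two non-elementary cusp-uniform actions on proper hyperbolic spaces, with the same peripheral subgroups and the same marked length spectrum, are related by a coarsely equivariant rough isometry \cite[Theorem 6.17]{WXY}; see also \cite[\S3]{PS}. This gives an equivariant homeomorphism of the boundaries, which we use to identify them.

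The cross-ratio of the four fixed points of two hyperbolic elements $\alpha,\gamma$ is determined by the limit of $\ell(\alpha^k)+\ell(\gamma^k)-\ell(\gamma^k\alpha^k)$; see \cite{Ot2} or \cite[\S3]{PS}. Such quadruples are dense, so the cross-ratio is preserved and (\ref{eqphi}) holds.

For $v\in SX_1$ let $Fv\in SX_2$ be the vector with the same endpoints $v^\pm$ such that
\begin{equation}\label{eqF}
\beta^2_{v^\pm}(\pi Fv)=\beta^1_{v^\pm}(\pi v)-2\varphi(v^\pm);
\end{equation}
compare \cite{Bi}. The conditions for the two signs are equivalent by (\ref{eqphi}). The map $F$ is a homeomorphism commuting with the flows. In both spaces one has $\beta_{\gamma\xi}(\gamma x)=\beta_\xi(x)-\beta_\xi(\gamma^{-1}o)$. Together with (\ref{eqphi}), this yields
$$2\varphi(\gamma\xi)-2\varphi(\xi)=\beta^2_\xi(\gamma^{-1}o_2)-\beta^1_\xi(\gamma^{-1}o_1),$$
and therefore $F$ is $\Gamma$-equivariant.

By Theorem \ref{teor2} we have $\Lambda_1=\Lambda_2$, so $F$ maps $\Lambda_1\otimes dt$ to $\Lambda_2\otimes dt$. The induced map $S\bar X_1\to S\bar X_2$ thus preserves the Liouville measures, whose total masses are $\vol(\mathbb S^m)\vol(\bar X_i)$.

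It remains to compare balls. If $x=\pi v$, one of the vectors $\pm v$ makes an angle at least $\pi/2$ with the segment from $x$ to $o$. Hence, in either space,
$$d(o,x)-\log2\le\max\big(-\beta_{v^+}(x),-\beta_{v^-}(x)\big)\le d(o,x).$$
By (\ref{eqF}), the difference $d(o_2,\pi Fv)-d(o_1,\pi v)$ is bounded. As $F$ preserves the Liouville measure, the inequalities between the volumes of balls follow.\qed

\pf{Corollary \ref{cor}}
In dimension at least $3$ one has $\pi_1(S\bar X_i)=\pi_1(\bar X_i)$, so the conjugacy induces an isomorphism of the fundamental groups. The classes of positive length are those represented by a closed orbit, and their length is its period. Hence the isomorphism preserves $\ell$, and Theorem \ref{teor1} applies.\qed

\section{Rigidity of the Liouville current}

We now prove Theorem \ref{teor2}. The first subsection contains the regularity estimate which replaces H\"older continuity. The second states three facts on oscillatory integrals, whose proofs are deferred to the Appendix. The comparison of the two currents is in \S\ref{secproof}.

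\subsection{On the mean curvature of horospheres}

Let $\bar X=\Gamma\backslash X$ have finite volume, and let $\|\cdot\|_1$ be the $L^1$ norm for the Liouville measure of $S\bar X$.

\begin{proposition}\label{propmean}
Let $\theta_0=1/(b+3n+4)$. For every large $L$ there is a $\Gamma$-invariant $L$-Lipschitz function $H_L:SX\to[m,mb]$ such that
$$\|H-H_L\|_1\le CL^{-\theta_0},$$
and $H_L\to H$ uniformly on compact sets as $L\to\infty$.
\end{proposition}

We need a smoothing operator, which will serve again later. Let $k\ge0$ be a smooth function on $[0,\infty)$, constant near $0$, supported in $[0,1)$, with $\int_{\R^n}k(|w|)\,dw=1$. For $\delta\le1$ put
$$P_\delta f(y)=\int_Xk_\delta(y,y')f(y')\,dy',\qquad k_\delta(y,y')=\delta^{-n}k\big(d(y,y')/\delta\big).$$
If $f$ is a tensor field, $f(y')$ is first transported to $y$ along the geodesic. The operator $P_\delta$ is symmetric and commutes with isometries. We have $J(r,v)=r^m(1+O(r^2))$ for $r\le1$, and $\nabla_yk_\delta$ is odd in polar coordinates about $y$. Therefore
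\begin{equation}\label{eqP1}
P_\delta1=1+O(\delta^2),\qquad\nabla P_\delta1=O(\delta).
\end{equation}

Let $R_\delta=P_\delta R/P_\delta1$, where $R$ is the curvature tensor. Being an average, $R_\delta$ is an algebraic curvature tensor with sectional curvatures in $[-b^2,-1]$. Since $R$ is bounded, parallel transport between points at distance at most $1$ has bounded covariant derivatives in both endpoints. Hence $|\nabla R_\delta|\le C/\delta$. The difference $G=R-R_\delta$ need not be small, but its integrals along most geodesics are. Let $G_v(t)$ be its value at $\pi\phi_tv$, transported back to $\pi v$.

\begin{lemma}\label{lemmaaverage}
Let $0<\tau<1$ and $\delta=\tau^{3n+4}$. Then $\big\|\int_{-s}^0G_v(t)\,dt\big\|_1\le C(1+s)\tau$ for all $s\ge0$.
\end{lemma}

\pf{Proposition \ref{propmean}}
Take $\tau$ and $\delta$ as in the lemma, and let $s=\log(1/\tau)$. We work in a parallel frame along the geodesic of $v$. Let $U(t)$ be the shape operator of the horospheres centered at $v^-$. Let $\tilde U$ be the solution on $[-s,0]$ of
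$$\tilde U'+\tilde U^2+\cR_\delta=0,\qquad\tilde U(-s)=\mathrm{Id},\qquad\text{where }\cR_\delta=R_\delta(\cdot,\dot\gamma)\dot\gamma .$$
By Riccati comparison, $1\le\tilde U\le b$. Put $\tilde H(v)=\tr\tilde U(0)$.

Let $M(t)=\int_t^0(\cR-\cR_\delta)$ and $Y=U-\tilde U-M$. Then $Y'=-U(Y+M)-(Y+M)\tilde U$, so that $|Y|'\le-2|Y|+2b|M|$. As $M(0)=0$, we find
$$|H(v)-\tilde H(v)|\le C(1+s)e^{-2s}+C\int_{-s}^0e^{2t}|M(t)|\,dt .$$
Lemma \ref{lemmaaverage} now gives $\|H-\tilde H\|_1\le C\tau$.

When $v$ moves at unit speed, its geodesic and a parallel frame along it move at speed at most $Ce^{bs}$ on $[-s,0]$. The matrix of $\cR_\delta$ then varies at speed at most $Ce^{bs}/\delta$. So does $\tilde U(0)$, because the linearized Riccati equation is contracting. Thus $\tilde H$ is Lipschitz with constant $C\tau^{-(b+3n+4)}$. We choose $\tau$ so that this constant equals $L$.

To obtain local uniform convergence, put
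$$H^-(v)=\inf_w\big(H(w)+Ld(v,w)\big),\qquad H^+(v)=\sup_w\big(H(w)-Ld(v,w)\big).$$
These functions are invariant and $L$-Lipschitz, and $m\le H^-\le H\le H^+\le mb$. They converge to $H$ uniformly on compact sets, since $H$ is bounded and continuous. The function $H_L=\min(H^+,\max(H^-,\tilde H))$ satisfies $|H-H_L|\le|H-\tilde H|$ and has all the required properties.\qed

\pf{Lemma \ref{lemmaaverage}}
Let $\Xi$ be a tensor field supported in a unit ball, with $|\Xi|+|\nabla\Xi|\le N$. By (\ref{eqP1}) we have $|\Xi-P_\delta\Xi|\le C\delta N$ and $R_\delta-P_\delta R=O(\delta^2)$. The symmetry of $P_\delta$ gives
\begin{equation}\label{eqweak}
\Big|\int_X\langle G,\Xi\rangle\Big|\le C\delta N .
\end{equation}
Since the flow preserves the Liouville measure,
$$\int_{S\bar X}\Big|\int_0^\tau G_v(t)\,dt\Big|^2=2\int_{\bar X}\Big[\int_{S_xX}\int_0^\tau(\tau-r)\,\langle G(x),G_v(r)\rangle\,dr\,dv\Big]dx .$$
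In the bracket, replace $dr\,dv$ by $r^{-m}dy$, and then $r^{-m}$ by $\max(r,\tau^3)^{-m}$. Each change costs $O(\tau^4)$. The bracket becomes $\int\langle G,\Xi\rangle$, where $\Xi$ is the radially parallel extension of $G(x)$ multiplied by $(\tau-r)_+\max(r,\tau^3)^{-m}$. Here $N\le C\tau^{-3n}$, so the bracket is $O(\tau^4)$ by (\ref{eqweak}).

As the volume is finite, it follows that $\|\int_0^\tau G_v\|_1\le C\tau^2$. To conclude, cut $[-s,0]$ into at most $s/\tau$ intervals of length $\tau$ and one shorter interval, and use the invariance of the measure again.\qed

\subsection{Oscillatory integrals in a box}

Fix a box in $X$. Choose a smooth function $\varrho$, supported in the unit ball of $\R^m$, with integral $1$ and with vanishing moments of degrees $1$ and $2$. Write $f^\lambda$ for the convolution of $f$ with $\lambda^{m/2}\varrho(\lambda^{1/2}\,\cdot)$.

An {\em amplitude} is a measurable function $q$ on $\R^m$ which vanishes outside $\frac12\Sigma$ and is bounded by a fixed constant. It may depend on $\lambda$. For $y\in\Omega^\pm$ and large $\lambda$ we set
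$$\e[y,q]=q^\lambda\,e^{i\lambda\beta_y^\lambda}\in C_c^\infty(\Sigma).$$
The smoothing fixes quadratic polynomials, and the Hessians of the $\beta_y$ are equicontinuous. So, uniformly on $\Sigma$ and in $y$,
\begin{equation}\label{eqsmoothing}
\partial^j(\beta_y^\lambda-\beta_y)=o(\lambda^{j/2-1})\quad(j\le2),\qquad\partial^j\beta_y^\lambda=o(\lambda^{j/2-1})\quad(j\ge3).
\end{equation}
The estimates in the next two lemmas are uniform in the points $y$ and in the amplitudes.

\begin{lemma}\label{lemmaphase}
Let $y^\pm\in\Omega^\pm$ and let $q^\pm$ be amplitudes. Let $q_0^\pm$, $A^\pm$ and $\eta\le1$ be numbers such that $|q_0^\pm|\le A^\pm$, and $|q^\pm-q_0^\pm|\le\eta A^\pm$ on the ball of radius $\lambda^{-1/3}$ about $z(y^-,y^+)$. Then
$$\Big(\frac{\lambda}{2\pi i}\Big)^{m/2}\!\int\e[y^+,q^+]\,\e[y^-,q^-]\,dz=\frac{q_0^+q_0^-\,e^{-2i\lambda(y^-|y^+)}}{\sqrt{\cD(y^-,y^+)}}+\big(O(\eta)+o(1)\big)A^+A^-+O(\lambda^{-\infty}).$$
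\end{lemma}

\begin{lemma}\label{lemmarank}
Let $W\subset\R^{2m}$ be open and bounded, and let $W'\subset W$ be compact. For large $\lambda$ there is an operator $\Pi$ on $L^2(\R^m)$, of rank at most $(\lambda/2\pi)^m\vol(W)$, such that
$$\big\|\e[y,q]-\Pi\,\e[y,q]\big\|_{L^2}=O(\lambda^{-\infty})$$
whenever $(z,\nabla\beta_y(z))\in W'$ at all points $z$ where $q(z)\ne0$.
\end{lemma}

The third lemma concerns smooth, compactly supported kernels. Let $O\subset\G$ be an open set of geodesics belonging to the box, and let $Q\subset O$ be compact. On the set of unit vectors based on $\Sigma$, choose a smooth function $\chi$ with values in $[0,1]$. We take it equal to $1$ on the velocities of the geodesics of $Q$, and compactly supported among the velocities of the geodesics of $O$. Fix also a nonzero $\zeta\in C_c^\infty(0,1)$ with $0\le\zeta\le1$.

From now on, for $(y,z)\in X\times\Sigma$, we write $r=d(z,y)$, and $v$ is the unit vector at $z$ pointing to $y$.

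\begin{lemma}\label{lemmaweyl}
Let $t_0\ge1$. Consider the operators $V_0^\pm:L^2(\Sigma)\to L^2(X)$ with kernels
$$V_0^\pm(y,z)=\chi(\pm v)\,\zeta(r-t_0)\,E_0(y,z)\,e^{i\lambda r},$$
where $E_0$ is smooth, positive and independent of $\lambda$, and $E_0^2J\ge c_0$ for $t_0\le r\le t_0+1$. Then $V_0^+(V_0^-)^t$ has at least $(\lambda/2\pi)^m(\Lambda(Q)-o(1))$ singular values larger than $c\lambda^{-m}$. The constant $c>0$ depends only on $c_0$, $\zeta$ and the box.
\end{lemma}

\subsection{Comparison of the currents: proof of Theorem \ref{teor2}}\label{secproof}

Identify the two boundaries, so that (\ref{eqphi}) holds. Given an element of $\G$, choose a box around it in $X_1$ and another in $X_2$. Let $O\subset\G$ be an open set whose closure lies in the interior of both boxes, and let $Q\subset O$ be compact. We shall prove that
\begin{equation}\label{eqgoal}
\Lambda_1(Q)\le\Lambda_2(O).
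\end{equation}
By regularity of the measures, this gives $\Lambda_1\le\Lambda_2$ near every geodesic, hence everywhere. The theorem then follows by exchanging the two metrics. Symbols without an index refer to $X=X_1$ and to its finite volume quotient $\bar X$.

\medskip
\noindent{\bf The weights.} Set
$$T=2\log\lambda,\qquad L=\lambda^{1/(10b)},\qquad\theta=\frac{\theta_0}{10b},\qquad\sigma=\frac{\theta}{48mb},$$
so that $\|H-H_L\|_1\le C\lambda^{-\theta}$. Let $\eps>0$ be small. In what follows, the constants $C$ and $c$ do not depend on $\eps$, and $\lambda$ is taken large once $\eps$ is fixed.

Choose $t_0\ge4$ with $e^{-2t_0}\le\eps$. Choose a $1$-Lipschitz function $\psi:S\bar X\to[0,1]$, equal to $1$ outside a compact set, with $\|\psi\|_1\le\eps^4$. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $(y,z)\in X\times\Sigma$ put
$$I=\int_0^r\psi(\phi_sv)\,ds,\qquad E=\exp\Big(-\frac12\int_0^rH_L(\phi_sv)\,ds\Big).$$
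With $\chi$ and $\zeta$ as above, define for $t_0\le t\le T$
$$a_t^\pm(y,z)=\chi(\pm v)\,\zeta(r-t)\,\vartheta\Big(\frac I{\sigma T}\Big)\,E\ \in[0,1].$$
Here $E$ is a Lipschitz substitute for $J^{-1/2}$. The factor $\vartheta$ discards the geodesics which spend too much time deep in the cusps.

Let $\cS$ be the set of unit vectors based on $\Sigma$ which make an angle at least $\pi/8$ with it, endowed with the measure $dz\,dv$. All errors will be measured against the majorant
$$A_t(y,z)=E\cdot\mathbf 1\{v\in\cS,\ |r-t|\le2,\ I\le4\sigma T\}.$$

\begin{lemma}\label{lemmaweights}
Let $\lambda$ be large and $t_0\le t\le T$.

\noindent (i) On the ball of radius $\lambda^{-1/(7b)}$ about $(y,z)$, the functions $a^\pm_t$ are bounded by $CA_t(y,z)$ and are Lipschitz with constant $CTL\,A_t(y,z)$.

\noindent (ii) There is a function $w\ge0$ on $\cS$ such that $A_t^2J\le w(v)$ and $\int_\cS w^2\le C$.
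\end{lemma}

Note that $TL\lambda^{-1/(7b)}\to0$, so the oscillation of $a^\pm_t$ on the ball in (i) is $o(1)A_t(y,z)$.

Let $Y^\pm$ be the set of those $y\in X$ for which $a_T^\pm(y,\cdot)$ is not identically zero. Its points are at distance $T+O(1)$ from $o$, so $\vol(Y^\pm)\le\lambda^C$. For $y\in Y^\pm$, both $y$ and $y_\infty$ are uniformly close, as $\lambda\to\infty$, to the endpoint $\xi^\pm$ of a geodesic of $O$. In particular $Y^\pm\subset\Omega^\pm$ for large $\lambda$. We define operators $V^\pm:L^2(\Sigma)\to L^2(X)$ by
$$V^\pm(y,\cdot)=\e\big[y,a_T^\pm(y,\cdot)\big]\quad\text{for }y\in Y^\pm,\qquad V^\pm(y,\cdot)=0\quad\text{otherwise}.$$

\begin{proposition}\label{proppropagation}
There are operators $V_0^\pm$ as in Lemma \ref{lemmaweyl}, with $E_0^2J\asymp1$, and unitary operators $\mathcal U^\pm$ on $L^2(X)$ such that, for large $\lambda$,
$$\|V^\pm-\mathcal U^\pm V_0^\pm\|_{\HS}\le C\eps .$$
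\end{proposition}

We postpone the proofs of the lemma and of the proposition, and first derive (\ref{eqgoal}) by studying the operator $K_1=V^+(V^-)^t$.

\medskip
\noindent{\bf Step 1: the kernel of $K_1$.} For $y^\pm\in Y^\pm$ let $z_1=z(y^-,y^+)$, and put
$$\mathcal M=\frac{a_T^+(y^+,z_1)\,a_T^-(y^-,z_1)}{\sqrt{\cD_1(y^-,y^+)}}\,e^{-2i\lambda(y^-|y^+)_1},\qquad\mathcal A=A_T(y^+,z_1)\,A_T(y^-,z_1).$$
Lemmas \ref{lemmaphase} and \ref{lemmaweights}(i) give
\begin{equation}\label{eqK}
(\lambda/2\pi i)^{m/2}K_1(y^+,y^-)=\mathcal M+o(1)\mathcal A+O(\lambda^{-\infty}).
\end{equation}
Moreover, by (\ref{eqtwopoints}) and Lemma \ref{lemmaweights}(ii),
\begin{equation}\label{eqA}
\int_{Y^+\times Y^-}\mathcal A^2\,dy^+dy^-\le C\int_\cS w(v)\,w(-v)\le C .
\end{equation}

\medskip
\noindent{\bf Step 2: the same kernel from $X_2$.} Let $y\in Y^\pm$. For $z\in\Sigma_2$ let $g_y(z)\in\G$ be the geodesic of $X_2$ through $z$ which tends to $y_\infty$ at time $\pm\infty$. When $g_y(z)$ belongs to both boxes, let $f_y(z)\in\Sigma_1$ be the crossing point of the geodesic of $X_1$ with the same endpoints. In that case we put
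$$q_y^+(z)=\sqrt{\frac{\cD_2}{\cD_1}\big(g_y(z)\big)}\;a_T^+\big(y,f_y(z)\big)\quad(y\in Y^+),\qquad q_y^-(z)=a_T^-\big(y,f_y(z)\big)\quad(y\in Y^-).$$
Otherwise we put $q_y^\pm(z)=0$.

Suppose that $q_y^\pm(z)\ne0$. Seen from $f_y(z)$, the points $y$ and $y_\infty$ make an angle $O(e^{-T})$. So the velocity at $f_y(z)$ of the $X_1$-geodesic $g_y(z)$ is $O(e^{-T})$-close to the support of $\chi$. Hence there is a compact set $Q'\subset O$ such that, for all large $\lambda$,
\begin{equation}\label{eqsupport}
q_y^\pm(z)\ne0\quad\Longrightarrow\quad g_y(z)\in Q'.
\end{equation}
In particular the $q_y^\pm$ are amplitudes for the box of $X_2$. Writing $\e_2$ for the functions $\e$ of that box, we define on $Y^+\times Y^-$
$$K_2(y^+,y^-)=e^{2i\lambda(\varphi(y^+_\infty)+\varphi(y^-_\infty))}\int\e_2[y^+_\infty,q^+_{y^+}]\;\e_2[y^-_\infty,q^-_{y^-}]\,dz .$$

We claim that $K_2$ also satisfies (\ref{eqK}). The geodesic $g=(y^-_\infty,y^+_\infty)$ stays in a fixed compact subset of the interior of both boxes. Let $z_2$ be the point where it crosses $\Sigma_2$, and let $|z-z_2|\le\lambda^{-1/3}$. The geodesic $g_{y^\pm}(z)$ shares one endpoint with $g$. Gradients of Busemann functions are Lipschitz, so by (\ref{eqholder}) the other endpoints are at distance $O(\lambda^{-1/(3b)})$, for either distance $d_\infty$. Thus $g_{y^\pm}(z)$ belongs to both boxes.

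By (\ref{eqbeta}), the points $f_{y^\pm}(z)$ and $z_1$ minimize uniformly convex functions on $\Sigma_1$ which differ by $O(\lambda^{-1/(3b)})$. Therefore
$$|f_{y^\pm}(z)-z_1|\le C\lambda^{-1/(6b)}\le\lambda^{-1/(7b)}.$$
Lemma \ref{lemmaweights}(i) and the uniform continuity of $\cD_1,\cD_2$ now allow us to apply Lemma \ref{lemmaphase} in $X_2$, with $\eta=o(1)$, $A^\pm=CA_T(y^\pm,z_1)$ and
$$q_0^+=\sqrt{\cD_2(g)/\cD_1(y^-,y^+)}\;a_T^+(y^+,z_1),\qquad q_0^-=a_T^-(y^-,z_1).$$
As for the phase, (\ref{eqphi}) and (\ref{eqbeta}) give
$$(y^-_\infty|y^+_\infty)_2-\varphi(y^+_\infty)-\varphi(y^-_\infty)=(y^-_\infty|y^+_\infty)_1=(y^-|y^+)_1+O(\lambda^{-2}).$$
This proves the claim. By (\ref{eqA}), and since $\vol(Y^\pm)\le\lambda^C$, we conclude that
\begin{equation}\label{eqK1K2}
\|K_1-K_2\|_{\HS}=o(\lambda^{-m/2}).
\end{equation}

\medskip
\noindent{\bf Step 3: counting.} For $y\in Y^+$, the coordinates of $g_y(z)$ relative to $\Sigma_2$ are $(z,-\nabla\beta^2_{y_\infty}(z))$. Let $W$ and $W'$ be the images of $O$ and $Q'$ under the coordinates $(z,-p)$, so that $\vol(W)=\Lambda_2(O)$. By (\ref{eqsupport}), Lemma \ref{lemmarank} applies to the first factor of the integral defining $K_2$. So, up to $O(\lambda^{-\infty})$ in Hilbert--Schmidt norm, $K_2$ equals an operator $K'$ of rank at most $(\lambda/2\pi)^m\Lambda_2(O)$.

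The trace norm of a product is at most the product of the Hilbert--Schmidt norms, and $\|V_0^\pm\|_{\HS}\le C$. Proposition \ref{proppropagation} and (\ref{eqK1K2}) therefore give
$$\mathcal U^+\,V_0^+(V_0^-)^t\,(\mathcal U^-)^t=K'+\mathcal E_1+\mathcal E_2,$$
where $\mathcal E_1$ has trace norm at most $C\eps$ and $\|\mathcal E_2\|_{\HS}=o(\lambda^{-m/2})$.

Let $c$ be the constant of Lemma \ref{lemmaweyl}, which does not depend on $\eps$. The operator $\mathcal E_1$ has at most $C\eps\lambda^m$ singular values larger than $\frac c2\lambda^{-m}$, and $\mathcal E_2$ has $o(\lambda^m)$ of them. By Ky Fan's inequalities for the singular values of a sum, and by Lemma \ref{lemmaweyl},
$$\Lambda_1(Q)-o(1)\le\Lambda_2(O)+C\eps+o(1).$$
Letting $\lambda\to\infty$ and then $\eps\to0$ proves (\ref{eqgoal}), and the theorem.\qed

The two remaining proofs use the following remark. The map $(v,s)\mapsto\phi_sv$ from the compact set $\cS\times[0,1]$ to $S\bar X$ is a local diffeomorphism, so it has bounded multiplicity and its Jacobian is bounded below. By invariance of the Liouville measure, for every $f\ge0$ on $S\bar X$ and every $t$,
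\begin{equation}\label{eqflowbox}
\int_\cS\int_t^{t+1}f(\phi_sv)\,ds\,dz\,dv\le C\|f\|_1 .
\end{equation}

\pf{Lemma \ref{lemmaweights}}
(i) Consider a Jacobi field on a segment of length at least $1$, with norm at most $1$ at both ends. By convexity its norm is at most $1$ everywhere, and its derivative is then bounded because the curvature is. Hence, for $1\le r\le T+3$, the quantities $v$, $r$, $I$ and $\log E$ are locally $CTL$-Lipschitz in $(y,z)$. On a ball of radius $\lambda^{-1/(7b)}$ they vary by $o(1)$. So if $a_t^\pm$ is nonzero somewhere in the ball, then $A_t=E$ at its center, and both bounds follow.

(ii) For large $\lambda$ we have $|H-H_L|\le\sigma$ on the relatively compact set $\{\psi<1\}$. Thus $|H-H_L|\le\sigma+mb\,\psi$ everywhere. Where $A_t\ne0$, this gives
$$\int_0^r|H-H_L|(\phi_sv)\,ds\le\sigma(T+2)+4mb\,\sigma T\le6mb\,\sigma T=\tfrac\theta4\log\lambda .$$
Let $\mathcal N$ be the set of those $v\in\cS$ for which $\int_0^{T+2}|H-H_L|(\phi_sv)\,ds>1$. By (\ref{eqflowbox}), its measure is at most $CT\lambda^{-\theta}$. By (\ref{eqJ}), we have $A_t^2J\le w:=C(1+\lambda^{\theta/4}\mathbf 1_{\mathcal N})$. Finally, $\int w^2\le C(1+T\lambda^{-\theta/2})\le C$.\qed

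\pf{Proposition \ref{proppropagation}}
We drop the sign $\pm$. Let $P=P_\delta$ with $\delta=\lambda^{-1/4}$, acting on the variable $y$, and put
$$u_t(y,z)=(Pa_t)(y,z)\,e^{i\lambda(r-t/2)}.$$
This is a smooth, compactly supported function of $y$. Since $|\nabla r|=1$,
\begin{equation}\label{eqwkb}
\Big(i\partial_t+\frac1{2\lambda}\Delta\Big)u_t=e^{i\lambda(r-t/2)}\Big[\,i\Big(\partial_t+\partial_r+\frac12\Delta r\Big)Pa_t+\frac1{2\lambda}\Delta Pa_t\Big].
\end{equation}
We estimate the right-hand side pointwise, using Lemma \ref{lemmaweights}(i) and the inequality $\delta TL\le\lambda^{-1/8}$.

First, $\Delta_yk_\delta=O(\delta^{-n-2})$, so the last term is $O(\lambda^{-1/2})A_t$.

Next, an integration by parts shows that the commutator $\partial_rP-P\partial_r$ has kernel
$$\nabla r(y)\cdot\nabla_yk_\delta+\nabla r(y')\cdot\nabla_{y'}k_\delta+k_\delta\,\Delta r(y').$$
The Hessian of $r$ is bounded where $r\ge1$. By the first variation formula,
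$$\nabla r(y)\cdot\nabla_yd(y,y')+\nabla r(y')\cdot\nabla_{y'}d(y,y')=O(d(y,y')),$$
so this kernel is $O(\delta^{-n})$. Its integral in $y'$ is $\partial_rP1$, which is $O(\delta)$ by (\ref{eqP1}). Writing $a_t(y')=a_t(y)+O(\delta TL)A_t(y)$, we get $(\partial_rP-P\partial_r)a_t=O(\lambda^{-1/8})A_t$.

Finally,
$$(\partial_t+\partial_r)a_t=-\frac12H_L(\phi_rv)\,a_t+\frac{\psi(\phi_rv)}{\sigma T}\,\vartheta'\Big(\frac I{\sigma T}\Big)\,\chi\,\zeta\,E .$$
Applying $P$ changes $a_t$ and $H_L(\phi_rv)a_t$ by $O(\lambda^{-1/8})A_t$. The last term vanishes unless $2\sigma T\le I\le3\sigma T$, so its image under $P$ is at most $CT^{-1}\mathbf 1\{I\ge\sigma T\}A_t$ in absolute value. In view of (\ref{eqJ}), the modulus of (\ref{eqwkb}) is therefore at most
$$C\Big(|H-H_L|(\phi_rv)+e^{-2t}+\lambda^{-1/8}+T^{-1}\mathbf 1\{I\ge\sigma T\}\Big)A_t .$$

We now take norms in $L^2(X\times\Sigma)$. For $0\le f\le C$, Lemma \ref{lemmaweights}(ii) and the Cauchy--Schwarz inequality give
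$$\|fA_t\|_{L^2}\le C\Big(\int_\cS\int_{t-2}^{t+2}f\,dr\,dz\,dv\Big)^{1/4}.$$
For $f=|H-H_L|(\phi_rv)$ the integral is $O(\lambda^{-\theta})$, by (\ref{eqflowbox}). For $f=\mathbf 1\{I\ge\sigma T\}$ it is $O(\eps^4)$, by (\ref{eqflowbox}) and Markov's inequality. The Laplacian of the complete manifold $X$ is essentially self-adjoint, and Duhamel's formula yields, for large $\lambda$,
$$\big\|u_T-e^{i(T-t_0)\Delta/2\lambda}u_{t_0}\big\|_{L^2}\le C\big(T\lambda^{-\theta/4}+e^{-2t_0}+T\lambda^{-1/8}+\eps\big)\le C\eps .$$

It remains to identify the two ends. At time $t_0$ the supports lie in a fixed compact set. There the factor $\vartheta$ equals $1$ for large $\lambda$, and $E$ converges uniformly to $\exp(-\frac12\int_0^rH)$. Let $E_0$ be a smooth function which approximates this limit with relative error at most $\eps$. Then $E_0^2J\asymp1$ by (\ref{eqJ}), and $\|u_{t_0}-e^{-i\lambda t_0/2}V_0\|_{L^2}\le C\eps$.

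At time $T$, recall that $r=d(o,y)+\beta_y(z)$. Lemma \ref{lemmaweights}(i) and (\ref{eqsmoothing}) give
$$u_T(y,z)=e^{i\lambda(d(o,y)-T/2)}\,V(y,z)+o(1)A_T(y,z),$$
and $\|A_T\|_{L^2}\le C$. Multiplication by a function of $y$ of modulus one is unitary, so the proposition follows.\qed

\section{Appendix}

We prove the three lemmas on oscillatory integrals. The first two differ from the usual statements in that the phases are controlled only in $C^2$.

\pf{Lemma \ref{lemmaphase}}
Substitute $z=z(y^-,y^+)+\lambda^{-1/2}x$, and put
$$\Phi(x)=\lambda\big(\beta_{y^-}^\lambda(z)+\beta_{y^+}^\lambda(z)+2(y^-|y^+)\big),\qquad h(x)=(q^+)^\lambda(z)\,(q^-)^\lambda(z).$$
We must evaluate $\int he^{i\Phi}dx$. Let $\Phi_0$ be the quadratic term in the Taylor expansion of $\beta_{y^-}+\beta_{y^+}$ at its minimum. By (\ref{eqsmoothing}), we have $\Phi-\Phi_0=o(1)$ on bounded sets, the derivatives of $\Phi$ of each order $j\ge2$ are bounded, and $|\nabla\Phi(x)|\ge|x|-1$. Integrating by parts $N$ times in the region $|x|\ge2$, we get, for every smooth $f$ compactly supported in the domain,
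\begin{equation}\label{eqibp}
\Big|\int fe^{i\Phi}dx\Big|\le C_N\int(1+|x|)^{-N}\max_{j\le N}|\partial^jf(x)|\,dx .
\end{equation}
The function $h$ and its derivatives are bounded. For $|x|\le\frac12\lambda^{1/6}$, the function $h-q_0^+q_0^-$ and its derivatives are $O(\eta A^+A^-)$.

Let $\kappa_\rho(x)=\kappa(x/\rho)$, where $\kappa$ is a cutoff equal to $1$ near $0$ and $\rho\ge1$ is fixed. Split
$$h=q_0^+q_0^-\kappa_\rho+(h-q_0^+q_0^-)\kappa_\rho+h(1-\kappa_\rho).$$
By (\ref{eqibp}), for large $\lambda$ the second term contributes $O(\eta A^+A^-)$ and the third contributes $O(A^+A^-/\rho)+O(\lambda^{-\infty})$, with constants independent of $\rho$. For the first term, Fresnel's formula gives
$$\int\kappa_\rho e^{i\Phi}=\int\kappa_\rho e^{i\Phi_0}+o(1)=(2\pi i)^{m/2}\,\cD(y^-,y^+)^{-1/2}+O(1/\rho)+o(1).$$
Since $\rho$ is arbitrary, the lemma follows.\qed

\pf{Lemma \ref{lemmarank}}
Choose a compact neighbourhood $W''\subset W$ of $W'$, and $\alpha\in(1,2)$ such that $\alpha^m\vol(W'')\le\vol(W)$. Tile $\R^m$ by cubes $I_j$ of small side $l$, and let $I_j'$ be the concentric cubes of side $\alpha l$. Take a smooth partition of unity $(\kappa_j)$ with $\kappa_j$ supported in the interior of $I_j'$.

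Given $f\in L^2(\R^m)$, expand each $\kappa_jf$ in a Fourier series on $I_j'$. The exponentials are $e^{i\lambda p\cdot z}$, with $p\in\frac{2\pi}{\lambda\alpha l}\mathbb Z^m$. Keep the term $(j,p)$ if $I_j'\times\{p\}$ is at distance at most $l$ from $W'$. Let $\Pi f$ be the sum of the terms kept, each extended by zero outside $I_j'$.

Each pair $(j,p)$ determines a cell of volume $(2\pi/\lambda\alpha)^m$ in $\R^{2m}$: the product of $I_j$ with the lattice cube centered at $p$. These cells have disjoint interiors. If $l$ is small and $\lambda$ is large, the cells of the pairs kept lie in $W''$. This gives the bound on the rank.

Let $f=\e[y,q]$ be as in the statement. If $(j,p)$ is discarded, then $|\nabla\beta_y^\lambda-p|\ge c(1+|p|)$ on the support of $\kappa_jf$. We have $\partial^iq^\lambda=O(\lambda^{i/2})$, and the derivatives of the phase satisfy (\ref{eqsmoothing}). So each integration by parts in the Fourier coefficient gains a factor $\lambda^{-1/2}(1+|p|)^{-1}$. The discarded terms therefore add up to $O(\lambda^{-\infty})$.\qed

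\pf{Lemma \ref{lemmaweyl}}
Everything here is smooth and compactly supported, and we use the standard semiclassical calculus \cite[Chapters 4 and 14]{Zw} with parameter $1/\lambda$. Write $V_0^\pm=a^\pm e^{i\lambda r}$, and put
$$\Psi^+=(\lambda/2\pi)^m\,(V_0^+)^*V_0^+,\qquad\Psi^-=(\lambda/2\pi)^m\,(V_0^-)^t\,\overline{V_0^-}.$$
These operators have kernels
$$\Psi^\pm(z,z')=(\lambda/2\pi)^m\int_Xa^\pm(y,z)\,a^\pm(y,z')\,e^{\pm i\lambda(d(y,z')-d(y,z))}\,dy .$$
For $z\ne z'$ the phase has no critical point in $y$ on the support, because a geodesic of $O$ meets $\Sigma$ only once. So the kernels are $O(\lambda^{-\infty})$ away from the diagonal.

Near the diagonal, write the phase as $\lambda\,(z-z')\cdot p(y,z,z')$. For $z'=z$, the vector $p$ is the coordinate $p$ of the geodesic with velocity $\pm v$. In particular $y\mapsto p$ is a submersion. Integrating along its fibres, we see that $\Psi^\pm$ is a pseudodifferential operator with compactly supported amplitude. Its principal symbol $s^\pm\ge0$ is given by
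$$s^\pm(z,p)\,dp=\Big(\int(a^\pm)^2J\,dr\Big)dv .$$
By Definition \ref{defbox}(b) we have $dp\asymp dv$. Hence $s^\pm\ge c_1$ on $Q$, where $c_1>0$ depends only on $c_0$, $\zeta$ and the box.

Let $K_0=(\lambda/2\pi)^mV_0^+(V_0^-)^t$. The operators $K_0$ are uniformly bounded, and for every $j\ge1$
$$(2\pi/\lambda)^m\tr(K_0^*K_0)^j=(2\pi/\lambda)^m\tr(\Psi^+\Psi^-)^j\longrightarrow\int(s^+s^-)^j\,dz\,dp .$$
By polynomial approximation, $(2\pi/\lambda)^m\tr f(K_0^*K_0)\to\int f(s^+s^-)\,dz\,dp$ for every continuous $f$ vanishing near $0$. Take $0\le f\le1$, equal to $0$ on $[0,c_1^2/4]$ and to $1$ on $[c_1^2,\infty)$. It follows that $K_0$ has at least $(\lambda/2\pi)^m(\Lambda(Q)-o(1))$ singular values larger than $c_1/2$.\qed

\end{document}
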